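\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

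\title{The Finsler--Thorpe trick in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend to dimension five Thorpe's characterization of positive sectional
curvature by means of $4$-forms. A curvature operator on $\R^5$ is positively
curved if and only if either some $4$-form makes it positive definite, or a
loop of $4$-forms makes it Lorentzian and interchanges the two halves of the
light cone. The same criterion holds on all arithmetically Cohen--Macaulay
varieties of almost minimal degree and codimension at least two whose real
points are Zariski dense. In particular, it applies to ternary sextics and
quaternary quartics.
\end{abstract}

\maketitle

\section{Introduction}

We regard an \emph{algebraic curvature operator} on $\R^n$ as a quadratic form
$R$ on $\Lambda^2\R^n$. Its \emph{sectional curvature} $\sec_R$ is the
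restriction of $R$ to the decomposable bivectors of unit length. A $4$-form
$\omega$ defines the quadratic form $\sigma\mapsto\omega(\sigma\wedge\sigma)$,
denoted by the same letter; these are the Pl\"ucker quadrics of the Grassmannian
$\Gr(2,n)$. Thus, $\sec_{R+\omega}=\sec_R$, and the Bianchi identity, which
merely selects one of the forms $R+\omega$, plays no role below. One says that
$R$ is \emph{strongly positive} (\emph{strongly nonnegative}) if some $R+\omega$
is positive definite (respectively, positive semidefinite).

A strongly positive operator has $\sec_R>0$. For $n\le4$ the converse is true as
well: this is the \emph{Finsler--Thorpe trick}, see \cite{Finsler,Thorpe}. In
higher dimensions, strong positivity remains a basic tool for verifying that a
metric is positively curved; see T.~P\"uttmann~\cite{Puttmann},
K.~Grove, L.~Verdiani, and W.~Ziller~\cite{GVZ}, and
R.~Bettiol and R.~Mendes~\cite{BM}. However, S.~Zoltek~\cite{Zoltek} discovered
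in 1979 that it is no longer a necessary condition if $n\ge5$.

This raises the problem of what should replace the trick in dimension five. The
cone $\{\sec\ge0\}$ is semialgebraic, as noted by A.~Weinstein~\cite{Weinstein}.
On the other hand, R.~Bettiol, M.~Kummer, and R.~Mendes~\cite{BKM} proved that
for $n\ge5$ it is not a spectrahedral shadow: no linear matrix inequality, with
however many auxiliary variables, describes it. They also constructed infinite
sequences of inner and outer approximations to this cone. We show that, for
$n=5$, the matrices $R+\omega$ still give an exact criterion, provided that one
takes into account their second eigenvalue and their monodromy.

\subsection{Principal results}\label{s.results}
If a real quadratic form $G$ has exactly one negative square, the set $\{G<0\}$
consists of two opposite convex cones; we call them the \emph{nappes} of~$G$. If,
in addition, $G$ is nondegenerate, it is called \emph{Lorentzian}. Over any
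family of forms with one negative square, the nappes constitute a double
covering. A loop in such a family is \emph{reversing} if its monodromy
interchanges the nappes.

The following theorem and its corollary are proved in \S\ref{proof.main}.

\begin{theorem}\label{th.main}
An algebraic curvature operator $R$ on $\R^5$ has $\sec_R>0$ if and only if at
least one of the following two conditions holds:
\begin{enumerate}
\item\label{i.definite}
there is a $4$-form $\omega$ such that $R+\omega$ is positive definite;
\item\label{i.loop}
there is a loop of $4$-forms $\omega_t$ such that $R+\omega_t$ is a reversing
loop of Lorentzian forms.
\end{enumerate}
If $\sec_R>0$ and \eqref{i.definite} fails, the space of Lorentzian forms
$R+\omega$ is homotopy equivalent to $\RP^2$, and the nappes form its universal
covering.
\end{theorem}

Denote by $\lambda_1\le\lambda_2\le\dots$ the eigenvalues of a quadratic form. In
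dimension four, the trick states that
$\min\sec_R=\max_\omega\lambda_1(R+\omega)$.

\begin{corollary}\label{cor.minmax}
For any algebraic curvature operator $R$ on $\R^5$ one has
\[
\min\sec_R=\max\Bigl\{\max_\omega\lambda_1(R+\omega),\
 \sup_\gamma\min_{\omega\in\gamma}\lambda_2(R+\omega)\Bigr\},
\]
where $\gamma$ runs over the loops of $4$-forms along which $\lambda_1$ is simple
and its eigenlines form a M\"obius band. In particular,
\[
\max_\omega\lambda_1(R+\omega)\le\min\sec_R\le\max_\omega\lambda_2(R+\omega).
\]
\end{corollary}

For a typical operator, a reversing loop can be found on a canonical algebraic
surface. We say that $R$ is \emph{nonsingular} if the quadric $R=0$ is
transversal to the complex Grassmannian. Let $Z(R)$ be the set of forms
$R+\omega$ having seven positive squares, one negative square, and a kernel of
dimension two. The next statement is proved in \S\ref{proof.surface}.

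\begin{addendum}\label{add.surface}
Let $R$ be an algebraic curvature operator on $\R^5$ which is not strongly
nonnegative.
\begin{enumerate}
\item\label{i.surface}
If $R$ is nonsingular, then $\sec_R>0$ if and only if $Z(R)$ contains a reversing
loop. In this case, $Z(R)$ is a closed smooth surface, and such a loop is found
on a component diffeomorphic to $\RP^2$.
\item\label{i.squares}
If $\sec_R\ge0$, then $\sec_R=g_1^2+\dots+g_7^2-g_0^2$ for some $2$-forms
$g_0,\dots,g_7$.
\end{enumerate}
\end{addendum}

The argument also has a global consequence, see \S\ref{proof.sphere}.

\begin{corollary}\label{cor.sphere}
If a Riemannian $5$-manifold has positive sectional curvature, but its curvature
operator is nowhere strongly positive, then the structure group of its tangent
bundle reduces to $\{\pm1\}\times\SO(3)$, with $\SO(3)$ acting irreducibly. Any
positively curved metric on $S^5$ is strongly positive on a nonempty open set.
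\end{corollary}

Only a few properties of $\Gr(2,5)$ are needed for Theorem~\ref{th.main}. Let $V$
be a real vector space and $X\subset\PP(V\otimes\C)$ an irreducible nondegenerate
variety, defined over~$\R$ and with Zariski dense real part $X_\R$. According to
G.~Blekherman, G.~Smith, and M.~Velasco~\cite{BSV}, all quadratic forms
nonnegative on $X_\R$ are sums of squares on~$X$ if and only if
$\deg X=\codim X+1$. This result contains both the Finsler--Thorpe trick and
D.~Hilbert's theorem on ternary quartics~\cite{Hilbert}. We treat the next value
of the degree.

\begin{definition}\label{def.admissible}
A variety $X$ as above is \emph{admissible} if it is arithmetically
Cohen--Macaulay, of codimension $c\ge2$, and of degree $c+2$.
\end{definition}

Let $I$ be the space of real quadratic forms on $V$ that vanish on~$X$. The
\emph{Gram forms} of a quadratic form $f$ are the elements of the affine space
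$\cG(f):=f+I$. The following theorem is proved in \S\ref{proof.general}.

\begin{theorem}\label{th.general}
Let $X$ be an admissible variety of codimension~$c$. A quadratic form $f$ is
positive on $X_\R$ if and only if $\cG(f)$ contains either a positive definite
form or a reversing loop of Lorentzian forms. If $f$ is positive on $X_\R$ and
has no positive definite Gram form, the space of its Lorentzian Gram forms is
homotopy equivalent to $\RP^{c-1}$, the covering by nappes corresponding to
$S^{c-1}\to\RP^{c-1}$.
\end{theorem}

Apart from $\Gr(2,5)$, for which $c=3$, the admissible varieties include the
cubic Veronese surface ($c=7$), the quadratic Veronese threefold ($c=6$), and the
Segre variety $\PP^2\times\PP^2$ ($c=4$). Hence, Theorem~\ref{th.general}
characterizes positive ternary sextics, quaternary quartics, and biquadratic
forms in $3+3$ variables. These are the first cases where sums of squares do not
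suffice, see \cite{Hilbert,Choi}.

The criterion is a low-dimensional phenomenon: Theorem~\ref{th.main} fails on
$\R^n$ for all $n\ge18$, see Proposition~\ref{prop.large}. We do not decide the
cases $6\le n\le17$.

\subsection{Contents of the paper}
In \S\ref{S.centres} we describe the obstructions to perturbing a degenerate Gram
form. The geometry involved was found by G.~Blekherman~\cite{Blekherman} for
ternary sextics and quaternary quartics; for varieties of almost minimal degree,
see \cite{BSiV,CPSV}. We include short proofs of the facts that we use.

The principal results are proved in \S\ref{S.proofs}. The idea of studying a
system of quadrics through the index filtration of their linear span and the
Stiefel--Whitney classes of the eigenbundles is due to A.~Agrachev, see
\cite{Agrachev,AL}. The new point is that, for a positive form on an admissible
variety, the second eigenvalue has at most one critical point below the minimum
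of the form, and this point determines the topology. The proof of
Addendum~\ref{add.surface} is a continuity argument in the spirit
of~\cite{Hilbert}.

Appendix~\ref{S.examples} contains an explicit reversing loop and the
counterexamples in large dimensions.

\section{Centres of projection}\label{S.centres}

Throughout this section, $X\subset\PP(V\otimes\C)$ is an admissible variety of
codimension~$c$. All subspaces of $V$ are real, and $\PP(K)$ stands for the
complex projectivization of a subspace~$K$.

\subsection{The dual cone}\label{s.dual}
We regard a tensor $\ell\in\Sym^2V$ both as a linear functional on quadratic
forms on $V$ and as a quadratic form on $V^*$. Its \emph{support} is the smallest
subspace $K\subset V$ such that $\ell\in\Sym^2K$. Let
\[
\cS:=\bigl\{\ell\in\Sym^2V\bigm|\ell\ge0,\ \ell(I)=0\bigr\}.
\]
This is a closed pointed convex cone. Each of its elements $\ell$ is a sum of
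extreme ones, and the supports of the summands are contained in that of~$\ell$.

\begin{lemma}\label{lem.separation}
Let $K\subset V$ be a subspace and $f$ a quadratic form. If no Gram form of $f$
is positive definite on $K$, there is a nonzero extreme element $\ell\in\cS$
supported in $K$ and such that $\ell(f)\le0$.
\end{lemma}

\begin{proof}
Separating the affine space $(f+I)|_K$ from the open cone of positive definite
forms on $K$, we obtain a nonzero element $\ell\in\cS\cap\Sym^2K$ with
$\ell(f)\le0$. One of its extreme summands has the same properties.
\end{proof}

\subsection{Centres and their tensors}\label{s.centres}
A \emph{centre} is a subspace $K\subset V$ of dimension $c$ such that
$\PP(K)\cap X=\varnothing$. The projection from a centre is a finite morphism
$\pi_K\colon X\to\PP(V/K)$ of degree $c+2$. By a dimension count, any subspace
whose projectivization is disjoint from $X$ is contained in a centre.

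\begin{lemma}\label{lem.centre}
For a centre $K$, the restriction $I\to\Sym^2K^*$ is injective, and its image is
the hyperplane annihilated by a nondegenerate tensor $\ell_K\in\Sym^2K$.
\end{lemma}

\begin{proof}
Let $J$ be the homogeneous ideal of $X$, and let $A$ be its coordinate ring. A
basis $y$ of the space of linear forms vanishing on $K$ is a system of parameters
in~$A$, hence a regular sequence. Therefore, $J\cap(y)=(y)J$. Since $J$ contains
no linear forms, the latter ideal contains no quadrics, and the injectivity
follows.

The algebra $A/(y)$ has dimension $\deg X=c+2$ and is generated by~$K^*$; hence,
its Hilbert function is $(1,c,1)$. Thus, $I|_K$ is a hyperplane. A graded
Cohen--Macaulay domain with symmetric $h$-vector is Gorenstein
\cite[Theorem~4.4]{Stanley}. It follows that the multiplication
$K^*\otimes K^*\to(A/(y))_2$, which is $\ell_K$, is nondegenerate.
\end{proof}

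The tensor $\ell_K$ is defined up to a factor. We call $K$ \emph{definite} if
$\ell_K$ is definite; in this case, we always choose $\ell_K$ in~$\cS$.

\begin{lemma}\label{lem.extreme}
A nonzero extreme element $\ell\in\cS$ is either $v\otimes v$, where
$[v]\in X_\R$, or the tensor of a definite centre.
\end{lemma}

\begin{proof}
Let $K$ be the support of~$\ell$. If $\ell'\in\Sym^2K$ annihilates $I$, then
$\ell\pm\varepsilon\ell'\in\cS$ for small~$\varepsilon$, so that $\ell'$ is a
multiple of~$\ell$. If $\PP(K)$ contains a point $[v]\in X$, this observation
applies to the real and imaginary parts of $v\otimes v$; hence, $\ell$ has rank
one and $[v]$ is real. Otherwise, $K$ lies in a centre $K'$. By
Lemma~\ref{lem.centre}, the tensor $\ell$ is a multiple of $\ell_{K'}$, and
$K=K'$.
\end{proof}

\begin{lemma}\label{lem.onto}
Let $K$ be a centre. If $K$ is definite or $\deg X$ is odd, then $\pi_K$ maps
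$X_\R$ onto the real part of $\PP(V/K)$.
\end{lemma}

\begin{proof}
Since $X_\R$ is compact, it suffices to find a real point in a general real fibre
$\Gamma=X\cap\PP(M)$, where $M\supset K$ and $\dim M=c+1$. This fibre consists of
$c+2$ distinct points, and the case of odd degree is immediate.

Assume that $K$ is definite and $\Gamma$ has no real points. Since $X$ is
arithmetically Cohen--Macaulay, the homogeneous ideal of $\Gamma\subset\PP(M)$ is
the restriction of that of~$X$. Hence, $\Gamma$ spans $\PP(M)$ and $\ell_K$ is a
linear combination of the tensors $v\otimes v$, $[v]\in\Gamma$. Grouping
conjugate points, omitting the zero terms, and rescaling, we have
\[
\ell_K=\sum_{j=1}^k(a_j\otimes a_j-b_j\otimes b_j),\qquad
[a_j\pm ib_j]\in\Gamma.
\]
The $2k$ vectors $a_j$, $b_j$ satisfy at most one independent linear relation.
Thus, $\ell_K$ is induced from a form of signature $(k,k)$ by a map
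$M^*\to\R^{2k}$ whose image has dimension at least $2k-1$. On the other hand,
this image is positive semidefinite, so that its dimension is at most~$k$. It
follows that $k\le1$ and the rank of $\ell_K$ is at most one, contrary to the
assumption $c\ge2$.
\end{proof}

\subsection{Degenerate Gram forms}\label{s.degenerate}
The next statement is the key to the proof: with one kind of exception, the
kernel of a Gram form of a positive form can be made positive by an element
of~$I$.

\begin{proposition}\label{prop.key}
Let $G$ be a quadratic form on $V$ which is positive on $X_\R$. Then either there
is a form $\eta\in I$ positive definite on $\Ker G$, or $G\ge0$ and $\Ker G$ is a
definite centre.
\end{proposition}

\begin{proof}
If there is no such $\eta$, Lemma~\ref{lem.separation} with $f=0$ gives us a
nonzero extreme element of $\cS$ supported in $\Ker G$. Since $G$ does not vanish
on $X_\R$, its support is a definite centre $K\subset\Ker G$, see
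Lemma~\ref{lem.extreme}. The form $G$ descends to $V/K$, where it is positive
definite by Lemma~\ref{lem.onto}.
\end{proof}

\section{The positivity criterion}\label{S.proofs}

\subsection{The second eigenvalue}\label{s.flow}
Fix an admissible variety $X$, a quadratic form $f$, and a positive definite
form $E$ on $V$, with respect to which all eigenvalues are computed. Put
\[
\mu:=\max_{\cG(f)}\lambda_1,\qquad m:=\min_{X_\R}\frac fE,\qquad
\Omega_s:=\bigl\{G\in\cG(f)\bigm|\lambda_2(G)>s\bigr\}.
\]
The maximum is attained, since $X_\R$ spans $\PP(V)$ and, hence, all nonzero forms
in $I$ are indefinite. Clearly, $\mu\le m$.

\begin{lemma}\label{lem.flow}
If $\mu\le s<s'<m$, the inclusion $\Omega_{s'}\subset\Omega_s$ is a homotopy
equivalence.
\end{lemma}

\begin{proof}
As $\Omega_\mu$ is the increasing union of the open sets $\Omega_s$, $s>\mu$, it
suffices to consider the case $s>\mu$. Let
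\[
B:=\bigl\{G\in\cG(f)\bigm|s\le\lambda_2(G)\le s'\bigr\},\qquad
K(G):=\Ker\bigl(G-\lambda_2(G)E\bigr).
\]
We claim that there is a constant $C$ such that, for each $G\in B$, some form
$\eta\in I$ satisfies
\begin{equation}\label{eq.field}
\eta>E\ \text{ on $K(G)$},\qquad \|\eta\|<C\bigl(1+\|G\|\bigr).
\end{equation}
Note that these conditions are convex in $\eta$. They are also open in $G$: if
$G_k\to G$, any limit of unit vectors in $K(G_k)$ lies in $K(G)$.

For $G\in B$, the form $G-\lambda_2(G)E$ is positive on $X_\R$, since $s'<m$, and
it is not positive semidefinite, since $s>\mu$. By Proposition~\ref{prop.key},
there is a form $\eta$ satisfying the first inequality in~\eqref{eq.field}. By
the openness, the claim holds on any compact subset of~$B$.

Thus, if the claim fails, there is a sequence $G_k\in B$, $\|G_k\|\to\infty$, such
that \eqref{eq.field} has no solution for $G=G_k$ and $C=k$. Passing to a
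subsequence, we can assume that $G_k/\|G_k\|$ tends to a nonzero form
$\zeta\in I$ and $K(G_k)$ tends to a subspace $K_\infty\subset\Ker\zeta$. By the
injectivity in Lemma~\ref{lem.centre}, the space $K_\infty$ contains no centre.
Hence, each nonzero extreme element of $\cS$ supported in $K_\infty$ is a point
of $X_\R$ and takes a positive value on $f-s'E$. By Lemma~\ref{lem.separation},
there is $G'\in\cG(f)$ such that $G'>s'E$ on $K_\infty$. Choose $C'$ so that
$C'(G'-s'E)>E$ on $K_\infty$. For large $k$, the form $\eta_k:=C'(G'-G_k)\in I$
satisfies
\[
\eta_k=C'\bigl(G'-\lambda_2(G_k)E\bigr)\ge C'(G'-s'E)>E\quad\text{on $K(G_k)$},
\]
and $\|\eta_k\|=O(\|G_k\|)$. This contradiction proves the claim.

A partition of unity now yields a smooth vector field $\eta\colon\cG(f)\to I$ that
has at most linear growth and satisfies~\eqref{eq.field} on~$B$. Its flow is
complete. Along a trajectory $G(t)$, the one-sided derivatives of $\lambda_2$ are
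eigenvalues of the restriction of $\dot G(t)$ to $K(G(t))$, see
\cite[Chapter~II]{Kato}; they are greater than $1$ whenever $G(t)\in B$.
Therefore, the forward flow preserves both $\Omega_s$ and $\Omega_{s'}$, and at
time $s'-s$ it takes the former into the latter.
\end{proof}

\subsection{Proof of Theorem~\ref{th.general}}\label{proof.general}
If $f$ has a positive definite Gram form, it is positive on $X_\R$. Assume that
$f(v)\le0$ for some point $[v]\in X_\R$. Then, for each Lorentzian form
$G\in\cG(f)$, the vector $v$ lies in the closure of exactly one nappe of~$G$. This
defines a section of the covering by nappes, and no loop is reversing. Thus, each
of the two conditions is sufficient.

Conversely, let $f$ be positive on $X_\R$ and have no positive definite Gram form,
so that $\mu\le0<m$ for any choice of~$E$. Then $\Omega_0$ is the space of
Lorentzian Gram forms of~$f$. Indeed, any other form $G\in\Omega_0$ would be
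positive semidefinite with a kernel of dimension $1<c$, and
Proposition~\ref{prop.key} would let us perturb it to a positive definite Gram
form. Note also that, over each set $\Omega_s$ with $s\ge\mu$, the eigenvalue
$\lambda_1$ is simple, and its unit eigenvectors form a double covering. Whenever
$G-sE$ is Lorentzian, these two vectors lie in its two nappes.

By Lemmas~\ref{lem.separation} and~\ref{lem.extreme}, there is a definite centre
$K$ such that $\ell_K(f)\le0$. In view of Lemma~\ref{lem.flow}, we can replace $f$
with $f-\varepsilon E$, $0<\varepsilon<m$, and thus assume that $\ell_K(f)<0$.
The rest of the proof consists of two steps.

\subsubsection*{Step 1: the choice of $E$}
By Lemma~\ref{lem.centre}, any form $q$ on $K$ with $\ell_K(q)=\ell_K(f)$ is the
restriction of a Gram form of~$f$. Hence, some $G\in\cG(f)$ is negative definite
on~$K$. Let $G_0$ be a positive semidefinite form with kernel~$K$. Multiplying
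$G_0$ by a large constant, we can assume that
\begin{equation}\label{eq.E}
E:=G_0-G
\end{equation}
is positive definite. From now on, we compute the eigenvalues with respect to
this form; the set $\Omega_0$ and its covering by nappes are not affected. We
have $\lambda_1(G)=-1$, and $\ell_K(G'+E)=\ell_K(G_0)=0$ for all $G'\in\cG(f)$.
Therefore, $\mu=-1$, and Lemma~\ref{lem.flow} shows that $\Omega_0$ is homotopy
equivalent to
\[
\Omega_{-1}=G+W,\qquad W:=\bigl\{\eta\in I\bigm|\lambda_2(G_0+\eta)>0\bigr\}.
\]

\subsubsection*{Step 2: the homotopy type of $W$}
The inequality $\lambda_2>0$ means that a form is positive definite on some
hyperplane. Since $G_0$ vanishes on $K$, the set $W$ lies in the open cone
\[
D:=\bigl\{\eta\in I\bigm|\lambda_2(\eta|_K)>0\bigr\}.
\]
If $\eta\in W$ and $0<t\le1$, then $G_0+t\eta\ge t(G_0+\eta)$, so that $t\eta\in W$.
If $\eta\in D$, choose a hyperplane $H\subset V$ such that $\eta$ is positive
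definite on $H\cap K$. Then $G_0+t\eta$ is positive definite on $H$ for all small
$t>0$. It follows that any compact subset of $D$ is taken into $W$ by a small
homothety, whereas $W$ is preserved by all homotheties with ratio at most one.
Hence, the inclusion $W\subset D$ is a homotopy equivalence.

Equip $K$ with the Euclidean structure in which $\ell_K$ is the trace. By
Lemma~\ref{lem.centre}, the cone $D$ is the space of traceless forms on $K$ with
$\lambda_2>0$. Such a form has exactly one negative eigenline, and the forms with
a given negative eigenline are parametrized by the positive definite forms on its
orthogonal complement. Thus, $D$ is a fibre bundle over $\RP^{c-1}$ with convex
fibres. Finally, for $\eta\in W$, the form $G_0+\eta$ is negative on this
eigenline. Hence, its nappes correspond to the two orientations of the line, and
the covering by nappes is induced from $S^{c-1}\to\RP^{c-1}$. Since $c\ge2$, this
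covering is nontrivial.
\qed

\subsection{Proof of Theorem~\ref{th.main} and Corollary~\ref{cor.minmax}}\label{proof.main}
The Grassmannian $X:=\Gr(2,5)\subset\PP^9$ is arithmetically Cohen--Macaulay, of
codimension $3$ and degree~$5$, and its real points are Zariski dense. The space
$I$ is that of $4$-forms. Hence, Theorem~\ref{th.main} is a special case of
Theorem~\ref{th.general}.

A nonzero $4$-form on $\R^5$ has three positive and three negative squares.
Therefore,
\begin{equation}\label{eq.proper}
\lambda_2(R+\omega)\to-\infty\quad\text{as $\omega\to\infty$},
\end{equation}
locally uniformly in $R$, and the maxima in Corollary~\ref{cor.minmax} are
attained. Let $\gamma$ be a loop as in the corollary. Any unit decomposable
bivector $\sigma$ is orthogonal to the first eigenline of $R+\omega$ for some
$\omega\in\gamma$, and then $\sec_R(\sigma)\ge\lambda_2(R+\omega)$. Together with
$\mu\le m$, this proves the inequality ``$\ge$'' in the formula. The opposite
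inequality is obvious if $\mu=m$. Otherwise, it follows from
Theorem~\ref{th.main} applied to $R-s\cdot\id$ for $\mu<s<m$.
\qed

\subsection{Proof of Addendum~\ref{add.surface}}\label{proof.surface}
If $\sec_R(\sigma)<0$, the bivector $\sigma$ distinguishes a nappe of each form in
$Z(R)$. Hence, the existence of a reversing loop implies that $\sec_R\ge0$. For a
nonsingular operator this inequality is strict, as a zero of $\sec_R$ would be a
point of tangency.

For the converse, let $\cV$ be the open set of all quadratic forms on
$\Lambda^2\R^5$ that have positive sectional curvature and are not strongly
nonnegative, and let $\cU\subset\cV$ be the subset of nonsingular forms. A form in
$\cV\smallsetminus\cU$ is tangent to $X$ at a non-real point, hence also at the
conjugate point. By the biduality theorem \cite[Chapter~1]{GKZ}, the forms with
more than one point of tangency lie in a subvariety of codimension at least two.
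Therefore, the intersection of $\cU$ with each component of $\cV$ is connected and
dense in that component.

Let $R\in\cU$ and $K:=\Ker(R+\omega)$. Then $\PP(K)\cap X=\varnothing$, as
otherwise $R$ would be singular. If $\dim K\ge3$, then $K$ is a centre. Since
$\deg X=5$ is odd, Lemma~\ref{lem.onto} implies that $R+\omega\ge0$, which is
excluded. Thus, $\dim K\le2$ for all~$\omega$, and $Z(R)$ is given by the
equations $\lambda_2=\lambda_3=0$. By~\eqref{eq.proper}, the union of the sets
$Z(R)$ is proper over~$\cU$. If $\dim K=2$, then $K$ lies in a centre $K'$, and
the nondegeneracy of $\ell_{K'}$ implies that the restriction $I\to\Sym^2K^*$ is
onto. In other words, $R+I$ is transversal to the stratum of forms of corank two.
By Ehresmann's theorem, the sets $Z(R)$, $R\in\cU$, constitute a locally trivial
family of closed smooth surfaces.

It remains to find the required component $\RP^2$ for one form in each component
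of~$\cU$. Given $R\in\cU$, apply Lemmas~\ref{lem.separation}
and~\ref{lem.extreme} to $R+\varepsilon\cdot\id$, where $\varepsilon>0$ is small,
to find a definite centre $K$ with $\ell_K(R)<0$. Let $G$, $G_0$, and $E$ be as
in~\eqref{eq.E}. The segment $G+tE$, $0\le t<1$, lies in $\cV$, since $\ell_K$ is
negative on it. Hence, the component of $\cU$ containing $R$ contains forms $R'$
arbitrarily close to~$G_0$.

For a form $Q$ close to $G_0$, let $\Phi(Q)\in\Sym^2K^*$ be the Schur complement of
its positive definite block $Q|_{K^\perp}$. The differential of $\Phi$ at $G_0$ is
the restriction to~$K$. By Lemma~\ref{lem.centre} and the inverse function
theorem, the map
\[
I\times\R\ni(\omega,\tau)\longmapsto\Phi(R'+\omega-\tau E)\in\Sym^2K^*
\]
has a local inverse $q\mapsto(\omega_{R'}(q),\tau_{R'}(q))$, defined in a fixed
neighbourhood of $0$ and depending smoothly on~$R'$. The differential of
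$\tau_{G_0}$ at $0$ is $-\ell_K/\ell_K(E)$. Hence, the even function
\[
h(y):=\tau_{R'}(-y^2),\qquad y\in K^*,
\]
has uniformly positive definite Hessian in a fixed ball about the origin. The
value $h(0)$ is small. It is negative, since $R'+\omega_{R'}(0)-h(0)E\ge0$ and
$R'$ is not strongly nonnegative. Thus, the zero set of $h$ in this ball is a
$2$-sphere, and the map $y\mapsto R'+\omega_{R'}(-y^2)$ embeds its quotient by
$\pm1$ into $Z(R')$. The image is a closed surface, hence a component. The form
corresponding to $y$ is the difference of a positive semidefinite form and $y^2$,
where $y$ is extended by zero to~$K^\perp$. Its nappes are distinguished by the
sign of~$y$, so that any path from $y$ to $-y$ gives a reversing loop. This proves
statement~\eqref{i.surface}.

An operator as in statement~\eqref{i.squares} is a limit of forms $R_k\in\cU$.
By~\eqref{eq.proper}, any sequence of forms in $Z(R_k)$ has a limit point
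$R+\omega$. This limit satisfies $\lambda_2=\lambda_3=0$; hence, it has at most
seven positive squares and at most one negative square.
\qed

\subsection{Proof of Corollary~\ref{cor.sphere}}\label{proof.sphere}
At each point of the manifold we have $\mu\le0<m$. Let $\omega$ maximize
$\lambda_1(R+\omega)$, and put $G:=R+\omega-\mu\cdot\id\ge0$. No form in $I$ is
positive definite on $K:=\Ker G$; by Proposition~\ref{prop.key}, this kernel is a
definite centre. If $G'\ge0$ is obtained from another maximum $\omega'$, then
$\ell_K(G')=0$, so that $\omega'-\omega$ vanishes on~$K$. By
Lemma~\ref{lem.centre}, we have $\omega'=\omega$. Hence, $\omega$ and $K$ depend
continuously on the point.

It is classical that the planes in $\PP(\Lambda^2\C^5)$ disjoint from $\Gr(2,5)$
form a single orbit of $\PGL_5(\C)$, the stabilizer being $\PGL_2(\C)$ in its
irreducible representation; see \cite{MM,PV}. For a definite centre $K$, the
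stabilizer is defined over~$\R$ and preserves the conic $\ell_K$, which has no
real points. Hence, its real form is $\SO(3)$. This subgroup determines $K$, as
$\Lambda^2\R^5$ splits into irreducible summands of dimensions $3$ and~$7$. Since
all irreducible subgroups $\SO(3)\subset\GL_5(\R)$ are conjugate, the definite
centres form the homogeneous space $\GL_5(\R)/(\R^*\times\SO(3))$, and the field
$K$ is the required reduction.

The irreducible embedding $\SO(3)\subset\SO(5)$ induces multiplication by
$\pm10$ on $\pi_3=\Z$. The group $\pi_4(\SO(3))$ is generated by the composition of
a generator of $\pi_3$ and the suspended Hopf map, which has order two. Hence,
the induced map on $\pi_4$ is zero, and a reduction as above would trivialize the
tangent bundle of~$S^5$. Since $S^5$ is not parallelizable and strong positivity
is an open condition, the last assertion follows.
\qed

\appendix

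\section{Examples}\label{S.examples}

\subsection{An explicit reversing loop}\label{s.explicit}
Let $\SO(3)$ act irreducibly on $\R^5$, let $J_x\in\Lambda^2\R^5$ be the generator
of rotations about a unit vector $x\in\R^3$, and let $\Pi$ be the orthogonal
projection onto the span of all~$J_x$. Consider the operators
\[
R_r:=\id-r\Pi,\qquad r\ge1.
\]
For a fixed $x$, we have $\R^5=\R e_0\oplus C_1\oplus C_2$, where $C_k$ is a plane
rotated with speed~$k$. If $a$, $b$ are the unit bivectors of $C_1$, $C_2$, then
$J_x=a+2b$. Let $\omega_x$ be the $4$-form that acts as the Hodge star on
$\Lambda^2(C_1\oplus C_2)$, for the orientation $a\wedge b$, and by zero on
$e_0\wedge\R^5$. Note that $\omega_{-x}=\omega_x$. The form $R_r-t\omega_x$ splits
according to the weights of the rotation about~$x$. It equals $1-t$ in weight~$3$
and $1$ in weight~$2$, whereas in weight $1$ (twice) and weight $0$ its matrices
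are, respectively,
\[
\begin{pmatrix}1&0\\0&1+t\end{pmatrix}
 -\frac r5\begin{pmatrix}3&\sqrt6\\\sqrt6&2\end{pmatrix},
\qquad
\begin{pmatrix}1&-t\\-t&1\end{pmatrix}
 -\frac r5\begin{pmatrix}1&2\\2&4\end{pmatrix}.
\]
The trace of $\Pi\omega_x$ is $\frac45-2\cdot\frac25=0$, and the forms $\omega_x$
span the space of $4$-forms. Hence, the trace of $\Pi(R_r+\omega)$ equals
$3(1-r)\le0$ for all~$\omega$, and $R_r$ is not strongly positive.

If $r<\frac54$ and $t<1$ is close to $1$, the form $R_r-t\omega_x$ is positive
definite on the hyperplane $J_x^\perp$ and negative on $J_x$. Thus, it is
Lorentzian, and a path from $x$ to $-x$ gives a reversing loop. On the other hand,
$\sec_{R_r}(b)=1-\frac45r$. Hence, these loops certify the exact range
$r<\frac54$ of positive curvature.

\subsection{Large dimensions}\label{s.large}
As the dimension grows, no bounded number of negative squares suffices.

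\begin{proposition}\label{prop.large}
If $j\ge0$ and $n\ge12j+6$, there is an algebraic curvature operator $R$ on $\R^n$
such that $\sec_R>0$ and each form $R+\omega$ has more than $j$ negative squares.
\end{proposition}

\begin{proof}
Consider the following four $(3\times3)$-matrices, of the kind familiar from the
study of Choi's biquadratic form~\cite{Choi}:
\[
\kappa_0:=\id,\qquad\kappa_i:=2e_{i,i+1}+\tfrac12e_{i+1,i},\quad i=1,2,3,
\]
where $e_{ik}$ are the matrix units, with the indices taken modulo~$3$. Each
$(2\times2)$-minor, summed over these four matrices, gives zero. Their span
contains no matrix of rank one. Indeed, if $\sum x_i\kappa_i$ has rank at most one,
then $x_i^2=x_0^2$ for all $i$ and $8x_1x_2x_3=x_0^3$, so that all $x_i$ vanish.

Put $k:=4j+1$, embed $\R^3\oplus(\R^3\otimes\R^k)$ into $\R^n$, and regard
$(3\times3k)$-matrices as bivectors. Such a bivector $\sigma$ is decomposable if
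and only if the matrix has rank at most one, and the coordinates of
$\sigma\wedge\sigma$ are its $(2\times2)$-minors, up to a common factor and fixed
signs. Hence, the span $\Lambda$ of all $\kappa_i\otimes u$, $u\in\R^k$, contains
no nonzero decomposable bivector, and $\sum_i\omega(\kappa_i\otimes u)=0$ for each
$4$-form~$\omega$ and each~$u$.

Let $R$ act as $-\id$ on $\Lambda$ and as a large multiple of $\id$ on
$\Lambda^\perp$, so that $\sec_R>0$; the Bianchi identity can be restored by adding
a $4$-form. If $R+\omega$ has at most $j$ negative squares, it is positive
semidefinite on a subspace of codimension~$j$. Since $k>4j$, this subspace
contains all four bivectors $\kappa_i\otimes u$ for some $u\ne0$. This contradicts
the equality
$\sum_i(R+\omega)(\kappa_i\otimes u)=-\sum_i\|\kappa_i\otimes u\|^2$.
\end{proof}

\end{document}
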